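# Abelian Cayley high-dimensional expanders: quasipolynomial degree in every dimension, polynomial degree up to dimension seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d$ and all large $n$, we construct a $d$-dimensional Cayley complex over $\mathbb F_2^n$ of degree $\exp((\log n)^{O_d(1)})$ in which every link is a two-sided $1/n$-spectral expander. For $d\ge3$, the best previous degree was $\exp(n^\varepsilon)$, even for a small constant spectral bound. For $d\le7$ and every fixed spectral bound, we obtain degree polynomial in $n$, with each edge in a bounded number of faces. Polynomial degree was previously known only for $d=2$. The first construction uses iterated sums and a weighted count of constraints. The second uses the basic representation of the loop group of $E_8$.

## 1. Introduction

A *Cayley complex* over an $\mathbb F_2$-vector space $V$ is a pure, translation-invariant simplicial complex with vertex set $V$. Its *degree* is the size of the set $S$ of neighbours of $0$. The *link graph* of a face is the one-skeleton of its link.

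A graph is a *$\lambda$-expander* if it is connected and all nontrivial eigenvalues of its random walk lie in $[-\lambda,\lambda]$. A $d$-dimensional complex is a *$\lambda$-local spectral expander* if the link graph of every face of dimension at most $d-2$, including the empty face, is a $\lambda$-expander.

Link graphs carry the weights induced by a distribution on top faces. Except in Corollary 3, this distribution is uniform and our complexes are *regular*: the number of $(j+1)$-faces containing a $j$-face depends only on $j$. All link graphs are then unweighted.

### Previous results

Cayley graphs over $\mathbb F_2^n$ can expand with degree $O(n)$ [AR]. For complexes, the following bounds were known for arbitrarily small fixed $\lambda>0$.

| Source | Dimension | Degree |
|---|---|---|
| Golowich [Go23] | every $d$ | $2^{O(\sqrt n)}$ |
| Dikstein, Liu and Wigderson [DLW] | every $d$ | $2^{n^\varepsilon}$, for any fixed $\varepsilon>0$ |
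| Mao [Mao] | $d=2$ | $n^{O(\log(2/\lambda))}$ |

Dikstein, Liu and Wigderson asked whether polynomial degree is possible. Mao answered this for $d=2$, with $O(\log n)$ triangles on each edge. Mao also deduced from [Go21] weighted complexes of linear degree in every dimension. Their spectral bound is $1/d$ in codimension two and $1/2$ for vertex links.

### New results

**Theorem 1.** Let $d\ge2$ and $C_d=8(d+1)^2\ln(2d+2)$. For every sufficiently large $n$ there is a regular $d$-dimensional Cayley complex over $\mathbb F_2^n$ that is a $\frac1n$-local spectral expander and has degree at most
$$\exp\big((\ln n)^{C_d}\big).$$
The faces containing $0$ can be listed deterministically in time $\exp(O((\ln n)^{C_d}))$.

In terms of the number $N=2^n$ of vertices, this lowers the degree from $\exp((\log N)^\varepsilon)$ to $\exp(\operatorname{poly}\log\log N)$ in every dimension.

**Theorem 2.** Let $2\le d\le7$ and $0<\lambda<1$. For every sufficiently large $n$ there is a regular $d$-dimensional Cayley complex over $\mathbb F_2^n$ that is a $\lambda$-local spectral expander and has degree $n^{O(\log(2/\lambda))}$. Every edge lies in $O_\lambda(1)$ faces. The faces containing $0$ can be listed deterministically in time $n^{O_\lambda(1)}$.

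This answers the question of [DLW] for $3\le d\le7$. The bound on the number of faces per edge improves on [Mao] even for $d=2$.

**Corollary 3.** For every $d\ge2$, every $\varepsilon>0$ and all large $n$, there is a weighted $d$-dimensional Cayley complex over $\mathbb F_2^n$, of degree polynomial in $n$, that is a $(\frac18+\varepsilon)$-local spectral expander.

We do not obtain polynomial degree with arbitrarily small $\lambda$ when $d\ge8$. That case remains open.

### Ideas and their sources

For Theorem 1 we take a finite group $G$ generated by elements $u(a)$, $a\in\mathbb F_q^r$. We study maps $\Phi:G\to\mathbb F_q^r$ whose increment along $u(a)$ is parallel to $a$. These are parallel redrawings in the sense of rigidity theory [Wh]. They define an expanding complex of subspaces, which gives a Cayley complex as in [Go23].

The difficulty is to show that there are many such maps, since the constraints far outnumber the unknowns. We count both with weight $z^{\text{degree}}$. In a narrow range of $z$, the unknowns outweigh the constraints while the weighted number of coordinates on $G$ grows exponentially. This is a count of Golod–Shafarevich type [GS]. Related group-theoretic phenomena appear in Ershov's Golod–Shafarevich groups with property (T) [Er08] and in Jaikin-Zapirain's subgroup growth bound [Er11].

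Theorem 2 follows Mao in using functions that are affine in prescribed directions. We replace Mao's vector space by a congruence quotient of a loop group. Such quotients also underlie the complexes of [KO, OP]. The directions come from the root geometry of $E_8$, and the functions are matrix coefficients of the basic representation.

## 2. Preliminaries

Throughout, $q$ is a power of two and $k=\mathbb F_q$.

**Trickling down** [Opp]. Let $\tau$ be a face of dimension at most $d-3$ with connected link graph. If the link graphs of all faces $\tau\cup\{x\}$, $x\notin\tau$, are $\lambda$-expanders with $\lambda<1$, then the link graph of $\tau$ is a $\frac{\lambda}{1-\lambda}$-expander.

A *uniform blow-up* of a graph replaces the vertices by independent sets of equal size and the edges by complete bipartite graphs. It adds only zero eigenvalues to the random walk.

**Lemma 4.** Let $Y$ be a connected Cayley complex over $V$, and suppose $2\log_2(|S|+1)\le n\le\dim_{\mathbb F_2}V$. Then there is a connected Cayley complex over $\mathbb F_2^n$ whose vertex links are isomorphic to those of $Y$.

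*Proof.* If $\dim V>n$, some vector $x$ is not a sum of two elements of $S\cup\{0\}$. The map $V\to V/\langle x\rangle$ is then injective on $S\cup\{0\}$. By translation invariance, the faces through $0$ in the image of $Y$ are exactly the images of the faces through $0$ in $Y$. So the vertex link is unchanged. Repeat until the dimension is $n$. ∎

A *Grassmannian complex of rank $r$* is a finite family $\mathcal X$ of subspaces of a $k$-vector space, closed under taking subspaces, whose maximal members have dimension $r$. It is *regular* if the number of $(j+1)$-dimensional members containing a $j$-dimensional member depends only on $j$.

For $W\in\mathcal X$ with $\dim W\le r-2$, define a graph $\operatorname{Lk}(W)$. Its vertices are the members $W'\supset W$ of dimension $\dim W+1$. Two distinct vertices are adjacent if their sum lies in $\mathcal X$.

Part (b) below is the Grassmannian trickling-down theorem of Kaufman and Tessler [KT]. We include its short proof.

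**Lemma 5.** Let $\mathcal X$ be regular.

(a) Every eigenvalue of the walk on $\operatorname{Lk}(W)$ is at least $-1/q$.

(b) Suppose $\dim W\le r-3$ and $\operatorname{Lk}(W)$ is connected. Suppose also that $\operatorname{Lk}(W')$ has second eigenvalue at most $\gamma\in[0,1)$ for every vertex $W'$ of $\operatorname{Lk}(W)$. Then $\operatorname{Lk}(W)$ has second eigenvalue at most $\frac{\gamma}{q(1-\gamma)}$.

*Proof.* Factor out $W$, and call members of dimension $1,2,3$ points, lines and planes. Let $f$ be an eigenfunction on points with eigenvalue $\mu$ and $\mathbb Ef^2=1$. For a random line $\ell$,
$$0\le\mathbb E\Big(\sum_{x\in\ell}f(x)\Big)^2=(q+1)(1+q\mu).$$
This proves (a).

For (b), assume $\mu<1$. Choose a random plane and a random triple of points $x,y,y'$ spanning it. Given $x$, the pair $(x+y,x+y')$ is a uniform directed edge of $\operatorname{Lk}(x)$. Let $f_x(\ell)$ be the average of $f$ over the $q$ points of $\ell$ other than $x$. Then $f_x$ has mean $\mu f(x)$, and
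$$\mathbb E f_x(x+y)^2=\tfrac1q+(1-\tfrac1q)\mu,\qquad \mathbb E f_x(x+y)f_x(x+y')=\mu .$$
Apply the hypothesis to $f_x$ and average over $x$. This gives
$$\mu-\mu^2\le\gamma\big(\tfrac1q+(1-\tfrac1q)\mu-\mu^2\big)=\gamma(1-\mu)(\mu+\tfrac1q).$$
Divide by $1-\mu$ and rearrange. ∎

## 3. Every dimension

Fix integers $r\ge3$ and $L\ge1$, assume $q>L$, and put $E=k^r$.

### 3.1 The group

A *letter* is a nonzero $\alpha\in\mathbb Z_{\ge0}^r$. Its *weight* is $|\alpha|=\sum_i\alpha_i$, and for $a\in E$ we write $a^\alpha=\prod_i a_i^{\alpha_i}$. The weight $|w|$ of a word is the sum of the weights of its letters. Its *length* is its number of letters.

Let $R$ be the free associative $k$-algebra on symbols $X_\alpha$, modulo all words of weight greater than $L$. Put $T=\dim R$, and write $g(w)$ for the coefficient of the word $w$ in $g\in R$. Define
$$u(a)=1+\sum_\alpha a^\alpha X_\alpha\qquad(a\in E).$$
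For a subspace $B\le E$, let $G_B$ be the group generated by $\{u(a):a\in B\}$. Put $G=G_E$.

Every element of $G$ has constant term $1$. Hence $|G|\le q^T$, and $G$ is nilpotent of class at most $L$. Since $(1+y)^{2^e}=1+y^{2^e}$, every element has order at most $2L$.

Every linear map $M:E\to E$ induces an endomorphism $M_*$ of $R$ with $M_*u(a)=u(Ma)$. Explicitly, if $(Ma)^\beta=\sum_\alpha m_{\beta\alpha}a^\alpha$ as polynomials, put $M_*X_\alpha=\sum_\beta m_{\beta\alpha}X_\beta$. This substitution preserves weight.

For a word $w$ and a letter $\alpha$ with $|w\alpha|\le L$,
$$(g\,u(a))(w\alpha)=g(w\alpha)+g(w)\,a^\alpha. \tag{1}$$
Since $G$ is finite, each $g\in G$ is a product $u(a_1)\cdots u(a_m)$. For a word $w=\alpha^{(1)}\cdots\alpha^{(s)}$ of weight at most $L$, the coefficient $g(w)$ is then the *iterated sum*
$$\Sigma_w(a_1,\dots,a_m)=\sum_{i_1<\dots<i_s}a_{i_1}^{\alpha^{(1)}}\cdots a_{i_s}^{\alpha^{(s)}}.$$
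This formula defines $\Sigma_w$ for words of any weight.

Multiplying two such sums and sorting the indices gives the quasi-shuffle identity [Ho, DET]:
$$\Sigma_w\Sigma_{w'}=\sum_v\Sigma_v. \tag{2}$$
Here $v$ runs, with multiplicity, over all interleavings of $w$ and $w'$, where a letter $\alpha$ of $w$ and a letter $\alpha'$ of $w'$ may also be merged into $\alpha+\alpha'$. Interleavings without merges are called *shuffles*.

### 3.2 The Grassmannian complex

Define
$$\mathcal S=\{\Phi:G\to E\ :\ \Phi(g\,u(a))-\Phi(g)\in ka\ \text{ for all }g\in G,\ a\in E\},$$
and let $V=\mathcal S^*$. For $g\in G$ and $f\in E^*$, let $[g,f]\in V$ be the functional $\Phi\mapsto f(\Phi(g))$. These functionals span $V$ and depend linearly on $f$. Because $\mathcal S$ contains the constant maps, $[g,f]$ determines $f$. Therefore
$$\mathcal X=\{[g,W]:g\in G,\ W\le E^*\}$$
is a Grassmannian complex of rank $r$.

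The space $\mathcal S$ is preserved by left translation and by $\Phi\mapsto M^{-1}\circ\Phi\circ M_*$ for $M\in GL(E)$. So $\mathcal X$ has linear automorphisms
$$[g,f]\mapsto[hg,f],\qquad [g,f]\mapsto[M_*g,\ f\circ M^{-1}]. \tag{3}$$
They act transitively on the members of each dimension. In particular, $\mathcal X$ is regular.

**Lemma 6.** We have $[g,B^\perp]=[g',B'^\perp]$ if and only if $B=B'$ and $gG_B=g'G_B$.

*Proof.* If $a\in B$ and $f\in B^\perp$, then $[g\,u(a),f]=[g,f]$ by the definition of $\mathcal S$. This proves sufficiency.

Conversely, suppose the two subspaces are equal. Since $[g,f]$ determines $f$, we get $B=B'$ and $[g,f]=[g',f]$ for all $f\in B^\perp$. By (3), we may assume $g'=1$ and $B=\langle e_1,\dots,e_b\rangle$. Thus
$$\Phi(g)-\Phi(1)\in B\qquad\text{for all }\Phi\in\mathcal S.$$
Call a letter $\alpha$ *outer* if $\alpha_i>0$ for some $i>b$.

For a word $w$ and $\beta\in\mathbb Z_{\ge0}^r$ with $|w|+|\beta|<L$, consider
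$$\Phi(h)=\big(h(w\,(\beta+e_i))\big)_{i=1}^r,$$
where $w\,(\beta+e_i)$ is $w$ followed by the letter $\beta+e_i$. By (1), the increment of $\Phi$ along $u(a)$ is $h(w)a^\beta\cdot a$. So $\Phi\in\mathcal S$, and $\Phi(1)=0$. It follows that $g$ vanishes on every word ending in an outer letter.

We claim that $g(w)=0$ whenever $w$ contains an outer letter. Write $w=w_1w_2$, where $w_1$ ends at the last outer letter, and induct on the length of $w_2$. Length zero was just treated. Otherwise, (2) gives
$$0=g(w_1)g(w_2)=g(w)+\sum_v g(v),$$
where the sum is over the interleavings other than concatenation. In each such $v$, the last outer letter is followed by a proper suffix of $w_2$. So $g(v)=0$ by induction, proving the claim.

Let $P:E\to B$ be the coordinate projection. The map $P_*$ kills outer letters and fixes the others. Hence $g=P_*g\in G_B$. ∎

### 3.3 Expansion

Put $D=1+2L\,4^LT\log_2q$.

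**Proposition 7.** Suppose $D^2/q\le1/2$. Then $\operatorname{Lk}(W)$ is a $(D^2/q)$-expander for every $W\in\mathcal X$ with $\dim W\le r-3$.

*Proof.* By symmetry, consider $W=[1,B^\perp]$ with $\dim B\ge2$. By Lemma 6, $\operatorname{Lk}(W)$ is the union of the cliques
$$Q_g=\{[g,H^\perp]:H\text{ a hyperplane of }B\},\qquad g\in G_B.$$
Each $a\in B$ lies in some hyperplane of $B$, so $Q_g$ meets $Q_{g\,u(a)}$. Thus the graph is connected.

We next bound its diameter. The $j$-th quotient of the lower central series of $G_B$ is abelian. It is generated by iterated commutators of $j$ generators, and each such commutator has word length at most $4^j$. An irredundant generating set of a finite group $K$ has at most $\log_2|K|$ elements. Working down the series, every element of $G_B$ therefore has word length at most $2L\,4^L\log_2|G_B|$. Hence $\operatorname{Lk}(W)$ has diameter at most $D$.

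By (3), the graph is transitive on directed edges, so the standard canonical-path argument applies. Choose independent uniform vertices $x,y$ and a uniform shortest path between them. Every edge is equally likely to lie on the path. Cauchy–Schwarz gives
$$\mathbb E_{x,y}(f(x)-f(y))^2\le D^2\,\mathbb E_{x\sim y}(f(x)-f(y))^2$$
for every real function $f$. The second eigenvalue is therefore at most $1-D^{-2}$.

This holds whenever $\dim W\le r-2$. For $\dim W\le r-3$, Lemma 5 now places all nontrivial eigenvalues in $[-1/q,\,D^2/q]$. ∎

### 3.4 The dimension of $V$

The explicit solutions used in Lemma 6 span at most $T$ dimensions. We now show that $\dim\mathcal S$ is exponential in a power of $T$.

Let $\mathcal O_j$ be the space of functions on $G$ spanned by the products
$$g\mapsto g(w_1)\cdots g(w_s),\qquad |w_i|\le L,\quad \sum_i|w_i|=j.$$
The total weight $j$ may be much larger than $L$. Put $o_j=\dim\mathcal O_j$, with $o_j=0$ for $j<0$. For $0<z<1$, define
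$$H(z)=\sum_{j\ge0}o_jz^j,\qquad x(z)=\sum_\alpha z^{|\alpha|}=(1-z)^{-r}-1.$$
The first series converges because $o_j\le|G|$.

**Lemma 8.** For $0<z<1$,
$$\dim\mathcal S\ \ge\ (1-z)\,\big(z-r(x(z)-1)\big)\,H(z).$$

*Proof.* Fix $j$. Apply (1) to a basis of $\mathcal O_j$ consisting of products, and extend linearly. This gives linear maps $\partial_\alpha:\mathcal O_j\to\mathcal O_{j-|\alpha|}$ such that
$$\varphi(g\,u(a))=\varphi(g)+\sum_\alpha a^\alpha(\partial_\alpha\varphi)(g).$$
We do not need these maps to be unique.

Suppose $\Phi=(\Phi_1,\dots,\Phi_r)\in\mathcal O_j^r$ satisfies, for some $\rho\in\mathcal O_{j-1}$ and all $i$,
$$\partial_{e_i}\Phi_i=\rho,\qquad \partial_\alpha\Phi_i=0\quad(\alpha\ne e_i). \tag{4}$$
Then $\Phi(g\,u(a))-\Phi(g)=\rho(g)\,a$, so $\Phi\in\mathcal S$.

Condition (4) says that the image of $\Phi$ in $\bigoplus_\alpha\mathcal O_{j-|\alpha|}^r$ lies in a given subspace of dimension $o_{j-1}$. Consequently, for every $j\ge0$,
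$$\dim\mathcal S\ \ge\ r\,o_j-r\sum_\alpha o_{j-|\alpha|}+o_{j-1}.$$
Multiply by $(1-z)z^j$ and sum over $j$. ∎

Order the letters. A *Lyndon word* is a nonempty word that is strictly smaller, lexicographically, than each of its nontrivial cyclic shifts. We use two classical facts ([Rad]; [Reu, Chapters 5 and 6]).

- Every word factors uniquely as a nonincreasing product of Lyndon words.
- If $l_1>\dots>l_s$ are distinct Lyndon words, then the largest of their shuffles is $l_1\cdots l_s$, and it occurs with multiplicity one.

**Lemma 9.** If there are $\ell$ Lyndon words of weight exactly $L$, then $H(z)\ge(1+z^L)^\ell$.

*Proof.* It suffices to show that the products $\prod_{w\in I}\Sigma_w$, indexed by the subsets $I$ of these Lyndon words, are linearly independent as functions on finite sequences in $E$. This gives $o_{sL}\ge\binom\ell s$.

Suppose there is a nontrivial relation. Let $m$ be the largest total length of a set $I$ occurring in it. Expand the products by (2), and apply the operator
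$$\varphi\longmapsto\sum_{J\subseteq[m]}(-1)^{m-|J|}\varphi\big((a_i)_{i\in J}\big).$$
It kills $\Sigma_v$ when $v$ has length less than $m$. For $v=\alpha^{(1)}\cdots\alpha^{(m)}$, it sends $\Sigma_v$ to the monomial $a_1^{\alpha^{(1)}}\cdots a_m^{\alpha^{(m)}}$.

Only the shuffles from sets of total length $m$ survive. Their letters have weight at most $L<q$, so distinct words give linearly independent functions on $E^m$. We obtain a nontrivial relation among the formal shuffle products of these sets. But those products have distinct largest words, each with coefficient one. This is a contradiction. ∎

**Proposition 10.** Put $\delta=1/(6r^2)$. There is a constant $c_r>0$ such that, for all sufficiently large $L$ and all $q>L$,
$$T=O_r\big((2r)^L\big),\qquad \dim_kV\ge\exp\big(c_r(1+\delta)^L/L\big).$$

*Proof.* Let $b_j$ be the number of words of weight $j$. Then
$$\sum_jb_jz^j=\frac1{1-x(z)}=\frac{(1-z)^r}{2(1-z)^r-1}.$$
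The unique pole of smallest modulus is $z_0=1-2^{-1/r}$, and it is simple. Thus $b_j=\Theta_r(z_0^{-j})$. Since $z_0\ge1/(2r)$, the bound on $T$ follows.

A word of weight $L$ that is a proper power is determined by a word of weight at most $L/2$. Every other word of weight $L$ is one of at most $L$ cyclic shifts of a Lyndon word. Hence
$$\ell\ge\frac1L\Big(b_L-\sum_{j\le L/2}b_j\Big)=\Omega_r(z_0^{-L}/L).$$

Take $z=(1+\delta)z_0$. Then $1-z=2^{-1/r}(1-y)$, where $y=\delta(2^{1/r}-1)$. For $r\ge3$ we have $(r+1)y<0.02$, and so
$$(1-z)^{-r-1}\le 2^{4/3}/0.98<3.$$
Since $x(z_0)=1$ and $x$ is convex,
$$r(x(z)-1)\le r(z-z_0)\,x'(z)\le3r^2\delta z_0=z_0/2.$$
Lemmas 8 and 9 now give
$$\dim V\ge(1-z)\,\frac{z_0}2\,\exp(\ell z^L/2).$$
Finally, $\ell z^L=\Omega_r((1+\delta)^L/L)$, which tends to infinity. ∎

### 3.5 Proof of Theorem 1

Take $r=d+1$ and $L=\lceil7r^2\ln\ln n\rceil$. Let $q$ be the power of two in $[n^2,2n^2)$.

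Then $(1+\delta)^L\ge(\ln n)^{1.1}$. For large $n$, Proposition 10 gives
$$\dim_kV\ge n,\qquad T=O_r\big((\ln n)^{7r^2\ln(2r)}\big).$$
Also $D=(\ln n)^{O_r(1)}$, so $D^2/q\le1/(2n)$.

Define a complex $Y$ on $V$. For $j\le d$, a set $\{x_0,\dots,x_j\}$ is a face if the $k$-span of its differences is a $j$-dimensional member of $\mathcal X$. This is a regular $d$-dimensional Cayley complex. Its generators are the vectors $[g,f]$ with $f\ne0$. They are closed under $k^\times$ and span $V$, so $Y$ is connected. Its degree is at most
$$q^{T+r}\le\exp((\ln n)^{C_d}).$$

Consider a face of dimension $j$, $0\le j\le d-2$, whose differences span $W$. The vertices of its link are partitioned into the sets $x_0+(W'\setminus W)$, where $W'$ runs over the vertices of $\operatorname{Lk}(W)$. The link graph is the corresponding uniform blow-up of $\operatorname{Lk}(W)$. Since $j\le r-3$, Proposition 7 shows that it is a $\frac1{2n}$-expander.

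Apply Lemma 4 to pass to $\mathbb F_2^n$. The links of nonempty faces are unchanged. Trickling down shows that the one-skeleton is a $\frac1n$-expander.

To construct the complex, enumerate $G$, solve the linear equations defining $\mathcal S$, and carry out Lemma 4. This takes time $q^{O(T+r^2)}$. ∎

## 4. Polynomial degree up to dimension seven

Let $\mathfrak g$ be the Chevalley Lie algebra of type $E_8$ over $k$, with root vectors $e_\alpha$ and coroots $h_\alpha=[e_\alpha,e_{-\alpha}]$. Normalize the invariant form so that $(\alpha,\alpha)=2$ for roots and $(e_\alpha,e_{-\alpha})=1$.

The algebra $\mathfrak g$ is spanned by the $e_\alpha$ and $h_\alpha$, and $[\mathfrak g,\mathfrak g]=\mathfrak g$. Because the Cartan matrix has determinant one, $\mathfrak g$ has trivial centre and its form is nondegenerate, also in characteristic two.

### 4.1 The directions

Use Bourbaki's numbering: the diagram is the path $1,3,4,5,6,7,8$, with node $2$ attached to node $4$. Let $\theta$ be the highest root. The six highest roots are
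$$\beta_1=\theta,\qquad \beta_{j+1}=\beta_j-\alpha_{9-j}\quad(1\le j\le5).$$
They satisfy $(\beta_i,\beta_j)=1$ for $i\ne j$. Put $A_j=\langle e_{\beta_1},\dots,e_{\beta_j}\rangle$, and let $\mathcal D$ be the set of $E_8(k)$-translates of $A_0,\dots,A_6$.

Each $A_j$ is stable under the standard Borel subgroup. The sum $\beta_1+\dots+\beta_j$ is the fundamental weight $\omega_{9-j}$ for $1\le j\le5$, and is $\omega_2+\omega_3$ for $j=6$. So the stabilizer of $A_j$ is the standard parabolic subgroup obtained by deleting node $9-j$, or nodes $2$ and $3$ when $j=6$.

The nodes $4,\dots,8$ induce $SL_6(k)$ on $A_6$. Hence $\mathcal D$ is a Grassmannian complex of rank six, and $E_8(k)$ is transitive on its complete flags. In particular, $\mathcal D$ is regular.

**Lemma 11.** For $A\in\mathcal D$ with $\dim A\le4$, the graph $\operatorname{Lk}(A)$ is a $\frac1q$-expander.

*Proof.* The stabilizer of $A_j$ is transitive on the vertices of $\operatorname{Lk}(A_j)$. It is generated by its subgroup fixing $A_{j+1}$ and by the $SL_2$ at node $8-j$. The latter moves $A_{j+1}$ inside $A_{j+2}$. So the graph is connected.

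For $j=4$, the relevant Levi factor is $SL_5$, on nodes $2,4,3,1$. The vertices correspond to node $4$, that is, to the two-dimensional subspaces of $k^5$. The six-dimensional members correspond to nodes $\{2,3\}$, that is, to pencils of such subspaces. Thus $\operatorname{Lk}(A_4)$ is the Grassmann graph $J_q(5,2)$. Its adjacency eigenvalues are [BCN, §9.3]
$$q(q+1)(q^2+q+1),\qquad q^2(q+1)-1,\qquad -(q+1).$$
It is therefore a $\frac1q$-expander. Lemma 5 gives the cases $j=3,2,1,0$ in turn. ∎

### 4.2 The loop group and its basic representation

Let $\Gamma=E_8(k[t])$, with root elements $x_\alpha(f)$. For $j\ge1$, let $\Gamma_j$ be the kernel of reduction modulo $t^j$. Taking the coefficient of $t^j$ embeds $\Gamma_j/\Gamma_{j+1}$ in $\mathfrak g$, and group commutators induce Lie brackets.

We use the following classical results.

**(F1)** The group $\Gamma$ is presented by the generators $x_\alpha(f)$ and the Steinberg relations: additivity in $f$ and Chevalley's commutator formula [Reh].

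**(F2)** The group $\Gamma_j$ is the normal closure in $\Gamma$ of the elements $x_\alpha(f)$ with $t^j\mid f$. This is the congruence subgroup theorem [Mat].

**(F3)** The basic representation [FK], reduced from its integral form [Ga], is a $k$-vector space
$$\mathbb B=\bigoplus_{j\ge0}\mathbb B_j,\qquad \mathbb B_j=\bigoplus_\mu\mathbb B_{j,\mu},\qquad \mathbb B_0=kv,$$
where $\mu$ runs over the root lattice. It satisfies
$$\mathbb B_{j,\mu}=0\quad\text{unless}\quad j\ge(\mu,\mu)/2. \tag{5}$$
For $X\in\mathfrak g$ and $j\in\mathbb Z$, there are operators $X_{(j)}$ of degree $j$, linear in $X$, with $X_{(j)}v=0$ for $j\le0$ and
$$[X_{(i)},Y_{(j)}]=[X,Y]_{(i+j)}+j\,\delta_{i+j,0}\,(X,Y). \tag{6}$$
The operator $(h_\alpha)_{(0)}$ acts on $\mathbb B_{j,\mu}$ as $(\alpha,\mu)$. The divided powers $(e_\alpha)_{(j)}^{\,l}/l!$ are defined on the integral form and shift the bidegree by $(lj,l\alpha)$. On any given vector they vanish for large $l$.

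For $j\ge0$, let $x_\alpha(ct^j)$ act as $\sum_l c^l(e_\alpha)_{(j)}^{\,l}/l!$. The Steinberg relations hold for these exponentials in characteristic zero, as polynomial identities in the coefficients. They therefore hold over $k$.

By (F1), we obtain an action of $\Gamma$ on $\mathbb B$. The subgroup $E_8(k)$ fixes $v$ and acts on the operators $X_{(j)}$ through the adjoint representation.

**Lemma 12.** If $g\in\Gamma_j$ has $t^j$-coefficient $X$, then $g$ acts as
$$1+X_{(j)}+(\text{terms of degree greater than }j).$$
If $X\ne0$, then $X_{(j)}v\ne0$. In particular, $g\mapsto gv$ is injective on $\Gamma_1$.

*Proof.* The elements of $\Gamma_j$ satisfying the first assertion form a subgroup. This subgroup is normalized by $E_8(k)$. It is also normalized by $x_\alpha(ct^i)$ for $i\ge1$, since conjugation by such an element changes neither the $t^j$-coefficient nor the operator's terms of degree at most $j$. It contains every $x_\alpha(f)$ with $t^j\mid f$. By (F2), it equals $\Gamma_j$.

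By (6), we have $Y_{(-1)}X_{(1)}v=(Y,X)v$, and $Y_{(-1)}X_{(j)}v=[Y,X]_{(j-1)}v$ for $j\ge2$. Nondegeneracy of the form and triviality of the centre give the second assertion by induction on $j$. ∎

**Lemma 13.** For each $a\in\bigcup\mathcal D$ there is a unique $\phi(a)\in\Gamma_1$ with
$$\phi(a)v=v+a_{(1)}v. \tag{7}$$
Its $t$-coefficient is $a$, and $\phi$ restricts to a group homomorphism on each $A\in\mathcal D$. The elements $\phi(a)$ generate $\Gamma_1/\Gamma_m$ for every $m$.

*Proof.* Uniqueness follows from Lemma 12. For $a=\sum_i c_ie_{\beta_i}\in A_6$, take
$$\phi(a)=\prod_i x_{\beta_i}(c_it).$$
The factors commute, so $\phi$ is a homomorphism on $A_6$.

A sum $\mu$ of $l\ge2$ of the $\beta_i$, with repetitions allowed, has $(\mu,\mu)/2\ge l+\binom l2>l$. By (5), all terms of degree at least two in $\phi(a)v$ vanish. This proves (7) on $A_6$. Conjugation by $E_8(k)$ handles the other members of $\mathcal D$.

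The set $\bigcup\mathcal D$ is closed under scalars. It contains each $e_\alpha$ and each $x_\alpha(1)e_{-\alpha}=e_{-\alpha}+h_\alpha-e_\alpha$. So it generates $\mathfrak g$ additively. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, iterated commutators of the $\phi(a)$ generate every quotient $\Gamma_j/\Gamma_{j+1}$. ∎

### 4.3 Exponentially many affine functions

Fix $s\ge1$ and put $U=\Gamma_1/\Gamma_{4s}$. Then $|U|\le q^{248(4s-1)}$.

Let $\mathcal C$ be the space of functions $F:U\to k$ such that $a\mapsto F(g\phi(a))$ is $k$-affine on $A$, for all $g\in U$ and $A\in\mathcal D$. It contains the constants and is closed under left translation.

**Proposition 14.** The space $\mathcal C$ separates the points of $U$, and $\dim_k\mathcal C\ge2^s$.

*Proof.* If $\xi$ is a $\Gamma_{4s}$-invariant linear functional on $\mathbb B$, then $F_\xi(g)=\xi(gv)$ is well defined on $U$. By (7), it belongs to $\mathcal C$. By Lemma 12, all functionals supported in degrees below $4s$ are invariant, and the resulting functions separate points.

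For the dimension bound we use a functional of degree $s^2$. Define
$$w_0=v,\qquad w_i=(e_\theta)_{(2i-1)}w_{i-1}\in\mathbb B_{i^2,\,i\theta}.$$
By (5), the operator $(e_{-\theta})_{(1-2i)}$ kills $w_{i-1}$. So (6) gives
$$(e_{-\theta})_{(1-2i)}w_i=\big(-2(i-1)+(2i-1)\big)w_{i-1}=w_{i-1}.$$
Thus $w_s\ne0$. Choose $\xi$ supported on $\mathbb B_{s^2,s\theta}$ with $\xi(w_s)=1$.

*The functional $\xi$ is $\Gamma_{4s}$-invariant.* Let $K$ be generated by the elements $x_\alpha(ct^j)$ with $j\ge2s$. For $l\ge1$ and $j\ge2s$,
$$\tfrac12(s\theta-l\alpha,\,s\theta-l\alpha)\ge s^2-2ls+l^2>s^2-lj.$$
Hence $\mathbb B_{s^2-lj,\,s\theta-l\alpha}=0$, and $K$ fixes $\xi$.

For $j\ge4s$, the $t^j$-coefficients of elements of $K\cap\Gamma_j$ include every $ce_\alpha$. They also include every $ch_\alpha$, from the commutator of $x_\alpha(ct^{2s})$ and $x_{-\alpha}(t^{j-2s})$. They therefore fill $\mathfrak g$. It follows that $\Gamma_{4s}\subseteq K\Gamma_m$ for every $m$. By Lemma 12, $\Gamma_m$ fixes $\xi$ when $m>s^2$. This proves invariance, so $F_\xi\in\mathcal C$.

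*Its translates span at least $2^s$ dimensions.* The elements $g_i=x_\theta(t^{2i-1})$, $1\le i\le s$, are commuting involutions. Define operators on $\mathcal C$ by
$$(y_iF)(g)=F(g_ig)-F(g).$$
They commute and have square zero. Moreover,
$$(y_1\cdots y_sF_\xi)(1)=\xi\Big(\prod_i(g_i-1)\,v\Big)=\xi(w_s)=1,$$
because a term of weight $s\theta$ must use exactly one $e_\theta$ from each factor.

Every nonzero ideal of $k[y_1,\dots,y_s]/(y_1^2,\dots,y_s^2)$ contains $y_1\cdots y_s$. So $F_\xi$ has zero annihilator in this algebra, which has dimension $2^s$. ∎

### 4.4 Proof of Theorem 2

It suffices to treat $d=7$ and take skeleta. Let $q$ be the least power of two with $q\ge9+1/\lambda$, and let $s=\lceil\log_2n\rceil$.

Put $V=\mathcal C^*$. Write $[g]\in V$ for evaluation at $g$, and let $\sigma:V\to k$ be evaluation on the constant function $1$. For $g\in U$ and $A\in\mathcal D$, put
$$W(g,A)=\operatorname{span}_k\{[g\phi(a)]:a\in A\}.$$
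The map $a\mapsto[g\phi(a)]$ is affine and takes values in the hyperplane $\sigma=1$. It is injective by Lemma 13 and Proposition 14. Thus $W(g,A)$ has dimension $\dim A+1$, and its slice $\sigma=1$ is identified with the coset $g\phi(A)$. Two facts follow.

- Every subspace of $W(g,A)$ not contained in $\ker\sigma$ is again of this form, since its slice corresponds to an affine subspace of $A$.
- The spaces of this form containing $W(g,A)$ are exactly the $W(g,A')$ with $A\le A'\in\mathcal D$. Different $A'$ give different spaces.

**The complex.** For $1\le j\le7$, declare $\{x_0,\dots,x_j\}\subseteq V$ to be a face if the values $\sigma(x_i)$ are distinct and the differences span, over $k$, a $j$-dimensional space $W(g,A)$. The two facts show that this defines a regular seven-dimensional Cayley complex.

Its generators are the vectors $c[g]$ with $c\in k^\times$ and $g\in U$. They generate $V$ additively, so the complex is connected. Its degree is
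$$(q-1)|U|\le q^{992s}\le(2n)^{992\log_2q}.$$

**Links of faces of dimension $1\le j\le5$.** Let the differences of the face span $W(g,A)$, so that $\dim A=j-1\le4$. A link vertex $y$ determines a vertex $A'$ of $\operatorname{Lk}(A)$, by the condition
$$y-x_0\in W(g,A')\setminus W(g,A).$$
It also determines a value $\sigma(y)$ different from all the $\sigma(x_i)$. Each such pair arises from exactly $q^j-q^{j-1}$ link vertices.

Two link vertices are adjacent exactly when their subspaces are adjacent in $\operatorname{Lk}(A)$ and their $\sigma$-values differ. So the link graph is a uniform blow-up of the tensor product $\operatorname{Lk}(A)\times K_{q-j-1}$. By Lemma 11, it is a $\frac1{q-7}$-expander.

Taking $j=1$ shows that the size of an edge link depends only on $q$.

**The remaining links.** The link graph of $0$ is
$$K_{q-1}\times\operatorname{Cay}\big(U,\{\phi(a):0\ne a\in\textstyle\bigcup\mathcal D\}\big).$$
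The second factor is connected by Lemma 13, and the first is connected and not bipartite. So the product is connected. By trickling down, it is a $\frac1{q-8}$-expander.

Proposition 14 gives $\dim V\ge n$. For large $n$, Lemma 4 lets us pass to $\mathbb F_2^n$. Trickling down once more bounds the one-skeleton by $\frac1{q-9}\le\lambda$.

**The algorithm.** Enumerate $U$ as matrices over $k[t]/(t^{4s})$, and compute $\phi$ from the product formula in Lemma 13. Then solve the linear equations defining $\mathcal C$ and apply Lemma 4. For fixed $q$, this takes time polynomial in $|U|$. The representation $\mathbb B$ is needed only in the analysis. ∎

## 5. Proof of Corollary 3

We may assume $\varepsilon<1$. Choose $b$ with $2^b\ge d+1/\varepsilon$. Let $Y$ be the seven-dimensional complex of Theorem 2 over $\mathbb F_2^{n-b}$, with $\lambda=\varepsilon$. We attach labels to repeated vertices, as in the product construction of [Go21].

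Choose a uniform top face $\tau$ of $Y$ and independent uniform vertices $y_0,\dots,y_d\in\tau$. Independently, choose uniformly random distinct labels $c_0,\dots,c_d\in\mathbb F_2^b$. The random set $\{(y_i,c_i)\}_{i=0}^d$ defines a weighted Cayley complex over $\mathbb F_2^n$ of polynomial degree.

By exchangeability, the link of a face is obtained by conditioning on the first $j\le d-1$ pairs. Let $\eta$ be the set of vertices of $Y$ appearing in those pairs. Conditionally, $\tau$ is uniform among the top faces containing $\eta$.

The link walk is the tensor product of two walks. One is the complete graph on the unused labels, which is an $\varepsilon$-expander. The other has as its random edge a pair $y,y'$ of independent samples from $\tau$.

Let $f$ satisfy $\mathbb Ef(y)=0$. Since $|\tau|=8$ and $Y$ is an $\varepsilon$-local spectral expander,
$$0\le\mathbb Ef(y)f(y')=\frac1{64}\operatorname{Var}\Big(\sum_{x\in\tau\setminus\eta}f(x)\Big)\le\frac{1+7\varepsilon}{64}\,\mathbb E\sum_{x\in\tau\setminus\eta}f(x)^2\le\frac{1+7\varepsilon}8\,\mathbb Ef(y)^2.$$
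Both factors are thus $(\frac18+\varepsilon)$-expanders, and so is their product. ∎
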